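\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[vlined,ruled,linesnumbered,norelsize]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\lcm}{\operatorname{lcm}}

\title{Counting Composites that Pass\\ a Nearly Quadratic Primality Test}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
One round of the strong probable prime test costs $(\log n)^{2+o(1)}$ bit operations. For this
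test, and for its refinements of comparable cost, the known upper bounds on the number of composites
up to $x$ that pass have the form $x^{1-o(1)}$. We give a deterministic test, again of cost
$(\log n)^{2+o(1)}$, that accepts every prime and at most $x^{o(1)}$ composites up to $x$.
In particular, a random $N$-bit integer that passes is composite with probability at most
$2^{-N+o(N)}$. The test applies the strong test to Gaussian periods of many small degrees.
Its analysis is unconditional and rests on a criterion for two integers to be
multiplicatively dependent.
\end{abstract}

\section{Introduction}

The strong probable prime test of Selfridge, Miller, and Rabin is fast, but it can be fooled.
A base for which an odd composite $n$ passes is called a strong liar, and we write $S(n)$ for the set
of these. Bach and Shallue \cite{BS} found an asymptotic formula for the number of $n\le x$ with
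$|S(n)|=2$, the composites that one round is sure to expose. We take up the question at the other
extreme. If we may spend essentially the time of one round, namely $(\log n)^{2+o(1)}$ bit
operations, how few composites need escape?

Put $L(x)=\exp(\log x\log\log\log x/\log\log x)$. Pomerance \cite{Pom} showed that for large $x$ at most
$x/L(x)^{1/2}$ composites up to $x$ pass the Fermat test to base $2$. Erd\H{o}s and Pomerance
\cite{EP} obtained $x/L(x)^{1+o(1)}$ for a random base, and explicit estimates for the strong test
appear in \cite{DLP}. These bounds are all $x^{1-o(1)}$. For the Fermat test this is
the truth, since there are $x^{1-o(1)}$ Carmichael numbers up to $x$ (a theorem of Kohlmeyer, Kruer,
Howe, and Huffman; see \cite{Gra26}). Stronger tests such as the Baillie--PSW test \cite{BW} and the
Frobenius tests \cite{Gran} perform very well in practice. To our knowledge, however, no bound
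$x^{1-c}$ with $c>0$ has been published for any test of cost $(\log n)^{2+o(1)}$, deterministic or
randomized.

The known ways to do better take more time. The randomized test of Couveignes, Ezome, and Lercier
\cite{CEL} reaches error probability $n^{-c}$ at cost $(\log n)^{5/2+o(1)}$. Deterministic algorithms that
never err \cite{AKS} can be made to cost $(\log n)^{6+o(1)}$ \cite{LP}. With the generalized Riemann
hypothesis the exponent falls to $4$ \cite{Mil,Shu}, and according to a recent preprint to $3$
\cite{Cubic}. A proof of that hypothesis has lately been announced (see \cite{Gra26,Shu}), but we make no
use of it. We prove the following.

\begin{theorem*}
There is a deterministic algorithm that takes $(\log n)^{2+o(1)}$ bit operations on input $n$,
accepts every prime, and accepts at most $x^{o(1)}$ composite numbers $n\le x$.
\end{theorem*}

The algorithm does not prove that a given number is prime. On the other hand, repeating the strong test
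cannot match it: we will see in Section \ref{sec:facts} that $o(\log x)$ rounds with random bases
still let through at least $x^{1/2-o(1)}$ composites on average.

To describe the test we need some notation. Throughout, $n$ has $N$ bits and $N$ is large. The
letters $p,q,r,\ell$ denote primes, $\log$ is the natural logarithm, $\zeta_r=\exp(2\pi i/r)$, and
$\Phi_q(n)=(n^q-1)/(n-1)$. We set
$$
w=\lfloor \log_2\log_2\log_2 N\rfloor,\qquad Z=\lfloor N^{1/w}\rfloor,\qquad R=N^2Z^5 .
$$
Thus $Z=N^{o(1)}$, although $Z$ exceeds every fixed power of $\log N$.

Call an odd prime $q\le Z$ \emph{available} if there is a prime $r\le R$ with $r\equiv1\bmod q$ such
that $n$ is not a $q$th power modulo $r$. Let $\cQ(n)$ be the set of available primes. For
$q\in\cQ(n)$ take the least such $r$ and form the Gaussian period $\theta_q=\sum_h\zeta_r^h$, where $h$
runs over the nonzero $q$th powers modulo $r$. Let $\cO_q$ be the ring of integers of
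$\QQ(\theta_q)$, and let $\sigma_q$ be its automorphism induced by $\zeta_r\mapsto\zeta_r^n$.
Congruences involving $\theta_q$ are taken in $\cO_q$.

\begin{definition}\label{def:ppp}
We say $n$ is a \emph{period probable prime of depth $Y$} if
\begin{enumerate}
\item $n$ is not a perfect power and has no prime factor up to $Y$;
\item for each $q\in\cQ(n)$, the period $\theta_q$ is a unit modulo $n$ and
$\theta_q^{\,n}\equiv\sigma_q\theta_q \bmod n$;
\item for each $q\in\cQ(n)$ and each prime power $\ell^i\mid\Phi_q(n)$ with $\ell\le Y$, the congruence
$\theta_q^{(n^q-1)/\ell^i}\equiv1$ holds either modulo $n$ or modulo none of the prime factors of $n$.
\end{enumerate}
If $n$ is also composite, it is a \emph{period pseudoprime of depth $Y$}.
\end{definition}

Condition (3) does for every $\ell\le Y$ what the strong test does for $\ell=2$. The depth controls
the count.

\begin{theorem*}
Uniformly for $A\ge1$, the number of $N$-bit period pseudoprimes of depth $N^A$ is at most
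$2^{(1/A+o(1))N}$.
\end{theorem*}

Trial division reaches depth $N^2$ in the time allowed, and so gives a simple test with at most
$x^{1/2+o(1)}$ pseudoprimes. To let $A$ grow we use curves of genus $2$.

The idea of the count is this. For all but a thin set of primes $p$, each $\theta_q$ has order at least
$p^\epsilon$ modulo $p$. Using many $q$ multiplies these orders together, so that $p$ determines $n$
modulo a high power of $p$. If the moduli coming from different $p\mid n$ are nearly coprime, then a small part of $n$
determines all of it. If they overlap heavily, condition (3) leaves few
possibilities for the remaining prime factors. This reasoning needs the prime factors of $n$ to be
small, and large ones are handled by our third theorem.

\begin{theorem*}
For each $\delta>0$ there is a $K$ with the following property. Let $2\le a,b\le x$ be integers, and
let $\cQ$ be a set of primes up to $(\log x)^{1/4}$ with $\sum_{q\in\cQ}1/q\ge K$. If for every
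$q\in\cQ$ there is a $j\ge0$ with $\gcd(a-b^j,\Phi_q(b))\ge x^\delta$, then $a$ and $b$ are
multiplicatively dependent.
\end{theorem*}

For a single $q$, the pigeonhole argument of \cite{AKS} reaches this conclusion when the gcd exceeds
roughly $x^{2\sqrt q}$. Here an arbitrarily small power of $x$ is enough, because $\sum 1/q$ diverges.

Several ingredients are borrowed. Showing that the factors of $n$ are congruent to powers of $n$ is the
method of \cite{APR}, and Gaussian periods and cyclic extensions are used for primality testing in
\cite{LP,CEL}. Conditions like (3) occur in \cite{FK,BB}. Setting aside primes of small order is
standard in pseudoprime counts \cite{Pom}. Factoring with curves of genus $2$ is due to Lenstra, Pila,
and Pomerance \cite{LPP1,LPP2}, and using an algorithm's input as its source of randomness is an idea
of Goldreich and Wigderson \cite{GW}.

\section{Facts about strong liars and periods}\label{sec:facts}

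We begin with the limitation of the ordinary strong test mentioned above. It is a direct consequence
of known results.

\begin{proposition}\label{prop:liars}
There are constants $c,k>0$ such that, for large $x$, at least $c\,x^{1/2}/(\log x)^k$ odd composites
$n\le x$ have $|S(n)|\ge cn$. Hence the expected number of composites up to $x$ that pass
$o(\log x)$ independent random rounds of the strong test is at least $x^{1/2-o(1)}$.
\end{proposition}

\begin{proof}
The linear forms $g+1,2g+1,\dots,kg+1$ are admissible. By a theorem of Maynard
\cite[Theorem 3.1]{May}, if $k$ is a large enough constant then at least two of them are prime for
$\gg X/(\log X)^k$ integers $g\in[X,2X]$. Let $n$ be the product of two such primes. By Monier's
formula \cite{Mon}, $|S(n)|=(4^v+2)h^2/3$, where $2^vh$, with $h$ odd, is the gcd of the two numbers
$p-1$ with $p\mid n$. This gcd is a multiple of $g$, so $|S(n)|\ge g^2/3\ge n/(3(k+1)^2)$. Each $n$ arises
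from at most $k$ values of $g$. Now take $X=\sqrt x/(2k+2)$.
\end{proof}

We turn to periods. Since $\zeta_r,\dots,\zeta_r^{r-1}$ is a basis of $\ZZ[\zeta_r]$, the $q$ conjugates
of $\theta_q$ form a $\ZZ$-basis of $\cO_q$. They are real, because $q$ is odd, and at most $R$ in absolute
value. The Galois group has order $q$, and $\sigma_q$ generates it because $n$ is not a $q$th power
modulo $r$. For any prime $p\ne r$, the power $\theta_q^{\,p}$ is congruent modulo $p$ to the image of
$\theta_q$ under $\zeta_r\mapsto\zeta_r^p$. The norm of $\theta_q$ is nonzero and at most $R^Z$ in absolute value. It follows that
every prime $n>\max(Y,R^Z)$ satisfies Definition \ref{def:ppp}.

By the \emph{type} of $n$ we mean the set $\cQ(n)$ together with the prime $r$ and the automorphism
$\sigma_q$ attached to each of its members. The $N$-bit integers fall into at most
$(RZ+1)^Z=2^{o(N)}$ types. Put
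$$
\gamma_q=\sigma_q\theta_q/\theta_q ,
$$
and for a prime $p$ modulo which $\theta_q$ is a unit, let $s_q(p)$ be the order of $\gamma_q$ in
$(\cO_q/p\cO_q)^*$. This number depends only on $q$, $p$, and the type.

\begin{proposition}\label{prop:orders}
Let $n$ be a period probable prime of depth $Y$, let $q\in\cQ(n)$, and let $p\mid n$.
\begin{enumerate}
\item[(a)] We have $s_q(p)\mid\Phi_q(n)$, and $p\equiv n^j\bmod s_q(p)$ for some $0\le j<q$.
\item[(b)] The residue of $n$ modulo $s_q(p)$ is determined by $q$, $p$, and the type of $n$.
\item[(c)] For $\ell\le Y$, the power of $\ell$ in $s_q(p)$ is the same for all $p\mid n$.
\end{enumerate}
\end{proposition}

\begin{proof}
We omit the subscript $q$ on $\theta$, $\sigma$, and $\gamma$. Applying $\sigma$ repeatedly to condition (2) gives
$\theta^{n^j}\equiv\sigma^j\theta\bmod n$ for all $j\ge 0$. So $\gamma\equiv\theta^{n-1}$ and
$\gamma^{\Phi_q(n)}\equiv\theta^{n^q-1}\equiv1\bmod n$. Since $r\nmid n$ and $\sigma$ is a generator, there is a
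$j<q$ with $\theta^p\equiv\sigma^j\theta\equiv\theta^{n^j}\bmod p$. Raising this to the power $n-1$ completes
the proof of (a).

Part (b) holds because $\gamma^n\equiv\sigma\gamma\bmod p$, and $\gamma$ and $\sigma$ depend only on the type.
For (c), the power of $\ell$ in $s_q(p)$ is determined by the set of $i$ for which $\ell^i\mid\Phi_q(n)$ and
$\gamma^{\Phi_q(n)/\ell^i}\equiv1\bmod p$. By condition (3) this set does not depend on $p$.
\end{proof}

For distinct primes $q,q'$ and any integer $b\ge2$ we have $\gcd(b^q-1,b^{q'}-1)=b-1$, so that
\begin{equation}\label{eq:coprime}
\gcd(\Phi_q(b),\Phi_{q'}(b))=1 .
\end{equation}
In particular, for fixed $p\mid n$ the orders $s_q(p)$ in Proposition \ref{prop:orders} are pairwise coprime.

Given a type and $\epsilon>0$, call a prime $p$ \emph{weak} if $s_q(p)\le p^\epsilon$ for some available
$q$, and \emph{ordinary} otherwise.

\begin{proposition}\label{prop:weak}
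The number of weak primes up to $P$ is at most $2Z(\log_2R)P^{2\epsilon}$.
\end{proposition}

\begin{proof}
Fix $q$ and $1\le s\le P^\epsilon$. The periods $\theta_q$ and $\sigma_q\theta_q$ are real and linearly
independent over $\QQ$, so $(\sigma_q\theta_q)^s-\theta_q^s\ne0$. The norm of this element is at most
$(2R^s)^q$ in absolute value, and it is divisible by $p^q$ whenever $s_q(p)=s$. There are therefore at most
$2s\log_2R$ such $p$. Sum over $q$ and $s$.
\end{proof}

\section{Preliminaries}

We use Mertens' estimate for $\sum_{q\le t}1/q$ without comment. Let $\pi(t,d,1)$ be the number of primes up to
$t$ that are $1$ modulo $d$. The first two lemmas are the Bombieri--Vinogradov theorem and a
special case of Gallagher's larger sieve.

\begin{lemma}[{\cite[Chapter 28]{Dav}}]\label{lem:bv}
There is a constant $B$ such that
$$
\sum_{d\le t^{1/2}/(\log t)^B}\left|\pi(t,d,1)-\frac{\pi(t)}{\varphi(d)}\right|
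=O\left(\frac{t}{(\log t)^3}\right).
$$
\end{lemma}

\begin{lemma}[\cite{Gal}]\label{lem:gallagher}
Suppose a set of positive integers up to $x$ meets at most $\nu$ residue classes modulo each prime in a
set $\mathcal R$, and that $\sum_{r\in\mathcal R}\log r\ge2\nu\log x$. Then the set has at most $2\nu$ elements.
\end{lemma}

Together they show that nearly every $n$ has many available primes.

\begin{lemma}\label{lem:available}
For fixed $K>0$, the number of $N$-bit integers $n$ with $\sum_{q\in\cQ(n)}1/q<K$ is at most $2^{o(N)}$.
\end{lemma}

\begin{proof}
There are at most $2^Z$ possibilities for $\cQ=\cQ(n)$, so we fix one whose reciprocal sum is below $K$.
Put $\alpha=\exp(-K-2)$ and let $\cP$ be the set of primes in $(Z^\alpha,Z]$ outside $\cQ$. For large $N$ we have
$\sum_{q\in\cP}1/q\ge1$. An integer up to $R$ has at most $k=\lceil\log R/(\alpha\log Z)\rceil$ prime
factors in $\cP$, counted with multiplicity. Since $k=O_K(w)$, we have $2^kk!=(\log N)^{o(1)}$.

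Let $\mathcal D$ be the set of squarefree $d\in(NZ,NZ^2]$ with all prime factors in $\cP$. Draw primes $q$
independently from $\cP$, with probability proportional to $1/q$, until their product exceeds $NZ$.
This takes at most $k$ draws, and the chance of a repeated prime is at most $k^2Z^{-\alpha}\le1/2$. A given
$d\in\mathcal D$ occurs with probability at most $k!/d$. Hence $\sum_{d\in\mathcal D}1/d\ge1/(2\,k!)$.
As $NZ^2=(R/Z)^{1/2}$, Lemma \ref{lem:bv} gives
$$
\sum_{d\in\mathcal D}\pi(R,d,1)\ge\frac{\pi(R)}{2\,k!}-O\left(\frac R{(\log R)^3}\right).
$$
A prime is counted at most $2^k$ times on the left. So at least $R/(\log R)^2$ primes $r\le R$ are $1$
modulo some $d\in\mathcal D$.

Take such $r$ and $d$, and suppose $\cQ(n)=\cQ$. No prime $q\mid d$ is available, so $n$ is a $q$th
power modulo $r$ for each of them, and hence a $d$th power. This confines $n$ to at most $\nu=2R/(NZ)$
classes modulo $r$. Since $R/(\log R)^2\ge2\nu N$ for large $N$, Lemma \ref{lem:gallagher} leaves at most $2\nu$
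values of $n$.
\end{proof}

The next lemma is Rankin's trick.

\begin{lemma}\label{lem:rankin}
Let $0<\epsilon\le c\le2$ and let $\cP$ be a set of primes. The number of $n\le x$ with all prime factors
in $\cP$ is at most $x^c\exp(O_\epsilon(\sum_{p\in\cP}p^{-c}))$. If every member of $\cP$ exceeds $y\ge1$, and
for each $P\ge1$ at most $BP^{c-\epsilon}$ members are at most $P$, then
$\sum_{p\in\cP}p^{-c}=O_\epsilon(By^{-\epsilon})$.
\end{lemma}

\begin{proof}
The count is at most $\sum_n(x/n)^c\le x^c\prod_{p\in\cP}(1-p^{-c})^{-1}$. By partial summation, the sum in the
second claim is at most $c\int_y^\infty BP^{-1-\epsilon}\,{\rm d}P$.
\end{proof}

The remaining three results are needed only in Section \ref{sec:algorithm}. An integer is $y$-smooth if it
has no prime factor above $y$. We write $\rho$ for Dickman's function. For $u\ge2$ it satisfies
$\rho(u)\ge u^{-O(u)}$ and $\rho'(u)/\rho(u)=O(\log u)$; see \cite{HT}. The following combines a theorem
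of Friedlander and Granville with the usual estimate for smooth numbers in long intervals.

\begin{lemma}[\cite{FG,HT}]\label{lem:smooth}
As $X\to\infty$, uniformly for $\exp((\log X)^{9/10})\le y\le X^{1/20}$ and $X^{2/3}\le h\le X$, the
interval $(X,X+h]$ contains $(1+o(1))\,h\,\rho(\log X/\log y)$ integers that are $y$-smooth.
\end{lemma}

For a separable sextic $f$, let $J_f$ be the Jacobian of the genus $2$ curve $y^2=f(X)$.

\begin{lemma}[{\cite[Theorem 1.1]{LPP2}}]\label{lem:lpp}
Let $\ell$ be a sufficiently large prime. For all but $O(\sqrt\ell)$ of the odd integers $z$ with
$|z-\ell^2|\le\frac12\ell^{3/2}$, the number of separable sextics $f\in\FF_\ell[X]$ with
$|J_f(\FF_\ell)|=z$ is $\gg\ell^{11/2}/(\log\ell\,\log\log\ell)^2$. The implied constants are absolute.
\end{lemma}

\begin{lemma}[\cite{GUV}]\label{lem:guv}
Let $\lambda\ge2m$ be positive integers and let $0<\eta<1$. There is a deterministic procedure that turns a
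string in $\{0,1\}^\lambda$ into a list of strings in $\{0,1\}^m$, in time $(\lambda/\eta)^{O(1)}$, with the
following property. For any $\mathcal U\subseteq\{0,1\}^m$ of density greater than $\eta$, fewer than $2^{2m}$ inputs
produce a list that misses $\mathcal U$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.5]{GUV} there is an explicit extractor for sources of length $\lambda$ and min-entropy $2m$, with
output length $m$, error $\eta$, and $O(\log(\lambda/\eta))$ auxiliary random bits. List its outputs for all values of those bits.
If $2^{2m}$ inputs missed $\mathcal U$, the uniform distribution on them would violate the extractor property.
\end{proof}

\section{Multiplicative dependence}

Here we prove the third theorem of the introduction. The hypothesis says that modulo a large number,
the point $(a,b)$ looks like the torsion point $(\zeta_q^j,\zeta_q)$. In the manner of Thue and Siegel, we build a
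polynomial that vanishes at many of these torsion points, to order about $T/q$ at the one belonging to $q$.
If $\kappa=\sum1/q$, the degree needed is about $T\sqrt\kappa$, while the orders add up to about $T\kappa$.
For large $\kappa$ this forces the polynomial to vanish at $(a,b)$. One more torsion point then identifies the
curve through $(a,b)$, much as in the theorem of Ihara, Serre, and Tate \cite{Lang}.

\begin{theorem}\label{thm:dependence}
For each $0<\delta<1$ there is a $K(\delta)$ with the following property. Let $2\le a,b\le x$ be
integers, and let $\cQ$ be a set of primes up to $z=(\log x)^{1/4}$ with $\sum_{q\in\cQ}1/q\ge K(\delta)$.
Suppose that for every $q\in\cQ$ there are integers $s_q\ge x^\delta$ and $0\le j_q<q$ with
$$
s_q\mid\Phi_q(b),\qquad a\equiv b^{j_q}\bmod s_q .
$$
Then $a^ub^v=1$ for some integers $u,v$, not both zero.
\end{theorem}

\begin{proof}
Choose $\kappa_0\ge36/\delta^2$ and put $K(\delta)=\kappa_0+4$. Let $T$ be the least integer for which
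$$
\kappa:=\sum_{q\in\cQ,\ q\le T}\frac1q\ge\kappa_0 .
$$
Then $\kappa\le\kappa_0+1$ and $\kappa\le\log\log T+O(1)$. By taking $\kappa_0$ large we may assume that $T$ is
as large as the inequalities below require. The primes in $(T,T^4]$ have reciprocal sum less than $2$, so
$\cQ$ contains a prime $q^*>T^4$. In particular $z>T^4$. Put
$$
D=\lfloor T\sqrt\kappa\rfloor\le T^{3/2},\qquad \mu_q=\lfloor T/q\rfloor\quad(q\in\cQ,\ q\le T),
$$
and write $\|G\|$ for the sum of the absolute values of the coefficients of a polynomial $G$.

\emph{The auxiliary polynomial.} We seek a nonzero $G\in\ZZ[U,V]$ of degree at most $D$ in each variable.
For each $q\in\cQ$ with $q\le T$, expand
\begin{equation}\label{eq:expand}
G(U,V)=\sum_{i\ge0}G_{q,i}(V)\,(U-V^{j_q})^i
\end{equation}
and require that $\Phi_q(V)^{\mu_q-i}$ divide $G_{q,i}(V)$ for $0\le i<\mu_q$. This is a system of
$$
\sum_q(q-1)\frac{\mu_q(\mu_q+1)}2\le\sum_q q\mu_q^2\le\kappa T^2<(D+1)^2
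$$
homogeneous linear equations in the $(D+1)^2$ coefficients of $G$, so it has a nonzero solution.

To bound a solution, note that the monomial $U^uV^v$ contributes $\binom uiV^{j_q(u-i)+v}$ to $G_{q,i}$,
and that this exponent is at most $TD$. The polynomial $\Phi_q^{\mu_q-i}$ is monic, with coefficients at most
$q^{T/q}\le2^T$. By long division, the equations have integer coefficients of size at most
$2^D(1+2^T)^{TD}\le\exp(T^4)$. There are at most $T^3$ equations, so Cramer's rule supplies a nonzero
integer solution with $\|G\|\le\exp(T^8)\le\exp(z^2)$.

\emph{Vanishing at $(a,b)$.} By \eqref{eq:expand}, $s_q^{\mu_q}$ divides $G(a,b)$. The $s_q$ are pairwise
coprime by \eqref{eq:coprime}, and $\mu_q\ge T/(2q)$. Hence $G(a,b)$ is divisible by
$$
\prod_qs_q^{\mu_q}\ge x^{\delta T\kappa/2}\ge x^{3T\sqrt\kappa}\ge x^{3D}.
$$
But $|G(a,b)|\le\exp(z^2)x^{2D}<x^{3D}$, and so $G(a,b)=0$. Let $F$ be an irreducible factor of $G$ in $\ZZ[U,V]$
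with $F(a,b)=0$. Mahler's inequalities \cite{Mah} give $\|F\|\le4^D\|G\|\le\exp(2z^2)$.

\emph{Identifying $F$.} From now on let $q=q^*$ and $j=j_q$. There is a ring homomorphism
$\ZZ[\zeta_q]\to\ZZ/s_q\ZZ$ sending $\zeta_q$ to $b$, and it sends $F(\zeta_q^j,\zeta_q)$ to $F(a,b)=0$.
So $s_q$ divides the norm of $F(\zeta_q^j,\zeta_q)$. That norm has absolute value at most
$\|F\|^q\le\exp(2z^3)<x^\delta$, since $z>2/\delta$. Therefore $F(\zeta_q^j,\zeta_q)=0$.

Sort the monomials $U^uV^v$ of $F$ into classes by the residue $k$ of $ju+v$ modulo $q$, and let $c_k$ be the sum of
the coefficients in class $k$. From $\sum_kc_k\zeta_q^k=0$ we see that the $c_k$ are all equal. Some class is
empty, because $(D+1)^2<q$, so every $c_k$ is zero. In particular some class has at least two monomials.

The difference $(u,v)$ of two exponent pairs in the same class satisfies $ju+v\equiv0\bmod q$ and $|u|,|v|\le D$.
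The determinant of any two such differences is a multiple of $q$ of size at most $2D^2<q$, so it is zero.
Thus all the differences are multiples of one primitive vector $(u_0,v_0)$. Put $W=U^{u_0}V^{v_0}$.
The part of $F$ in each class is a monomial times a polynomial in $W$ that vanishes at $W=1$. Hence $W-1$
divides $F$ in $\QQ[U^{\pm1},V^{\pm1}]$. As $F$ is irreducible, it equals $W-1$ times a unit of this ring.
Now $F(a,b)=0$ gives $a^{u_0}b^{v_0}=1$.
\end{proof}

\section{Period pseudoprimes}

We can now prove the second theorem of the introduction.

\begin{theorem}\label{thm:count}
Let $Y\ge N$ and $\beta=\log N/\log Y$. The number of $N$-bit period pseudoprimes of depth $Y$ is at most
$2^{(\beta+o(1))N}$ as $N\to\infty$, uniformly in $Y$.
\end{theorem}

\begin{proof}
Put $x=2^N$, fix $0<\epsilon<1/3$, and let $J=\lceil2/\epsilon^2\rceil$. It is enough to obtain the bound
$x^{\beta+5\epsilon+o(1)}$. By Lemma \ref{lem:available} we may assume that
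$\sum_{q\in\cQ(n)}1/q\ge\max(K(\epsilon^2),J)$. Since there are only $x^{o(1)}$ types, we may also fix the type of $n$.
This fixes the set of weak primes.

\emph{Ordinary prime factors are small.} Suppose $p\mid n$ is ordinary and $p>x^\epsilon$. Then
$s_q(p)>x^{\epsilon^2}$ for every $q\in\cQ(n)$. As $Z\le(\log x)^{1/4}$, Proposition \ref{prop:orders}(a) allows us to
apply Theorem \ref{thm:dependence} with $a=p$ and $b=n$. It shows that $n$ is a power of $p$. This is
impossible, since $n$ is composite and not a perfect power. So every ordinary prime factor of $n$ is at most
$x^\epsilon$.

\emph{Combining the orders.} Let $\cQ_0$ consist of the $J$ smallest available primes, and put
$$
e=\prod_{q\in\cQ_0}q\le Z^J=N^{o(1)},\qquad s(p)=\prod_{q\in\cQ_0}s_q(p).
$$
By Proposition \ref{prop:orders}, \eqref{eq:coprime}, and the Chinese Remainder Theorem, the following hold for $p\mid n$.
\begin{enumerate}
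\item[(i)] $p\equiv n^j\bmod s(p)$ for some $0\le j<e$.
\item[(ii)] Both $s(p)$ and the residue of $n$ modulo $s(p)$ are determined by $p$.
\item[(iii)] The largest $Y$-smooth divisor $s_0$ of $s(p)$ is the same for all $p\mid n$.
\item[(iv)] If $p$ is ordinary, then $s(p)>p^{2/\epsilon}$.
\end{enumerate}

\emph{Choosing a small divisor.} Start with $d=H=1$. As long as $H<x$ and some ordinary $p\mid n$ satisfies
$$
\lcm(H,s(p))\ge Hp^{1/\epsilon},
$$
take the least such $p$, replace $d$ by $dp$, and replace $H$ by $\lcm(H,s(p))$. No prime is taken twice, so the
process stops. At every stage $d\le H^\epsilon$. Before the last step $H<x$, and the last prime is at most
$x^\epsilon$, so the final $d$ is at most $x^{2\epsilon}$. By (ii), this $d$ determines both $H$ and the residue of $n$ modulo $H$.
It remains to show that at most $x^{\beta+3\epsilon+o(1)}$ values of $n$ lead to a given $d$.

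If $H\ge x$ there is at most one such $n$. Suppose then that $H<x$, and let $\cP_d$ be the set of ordinary primes that
divide some $n$ leading to $d$. Take $p\in\cP_d$ and such an $n$. Because the process stopped, (iv) gives
$$
\gcd(H,s(p))=\frac{H\,s(p)}{\lcm(H,s(p))}>p^{1/\epsilon}>p .
$$
In particular $d>1$, so by (iii) the largest $Y$-smooth divisor of $H$ is $s_0$. Thus $s_0$ is determined by $d$,
and $\gcd(H,s(p))$ is $s_0$ times a product of primes larger than $Y$. Keeping at most
$\lceil\log p/\log Y\rceil$ of these primes, counted with multiplicity, we obtain a number $t$ with
$$
s_0t\mid\gcd(H,s(p)),\qquad s_0t>p .
$$
By (i), $p$ is the least positive residue of $n^j$ modulo $s_0t$. Since $n$ is known modulo $H$, the prime $p$ is
determined by $d$, $t$, and $j$. Also $H$ has at most $N$ prime factors. So for large $N$ the number of $p\in\cP_d$ up to
$P$ is at most
$$
e\,(N+1)^{1+\log P/\log Y}\le e\,(N+1)\,P^{\beta+\epsilon}.
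$$

\emph{Counting.} We apply Lemma \ref{lem:rankin} with $c=\beta+3\epsilon$. Every member of $\cP_d$ exceeds
$Y\ge N$, by condition (1) of Definition \ref{def:ppp}. The last bound and Proposition \ref{prop:weak} therefore give
$$
\sum_{p\in\cP_d}p^{-c}=O_\epsilon(eN^{1-\epsilon})=o(N),\qquad
\sum_{p\text{ weak}}p^{-c}=O_\epsilon(Z\log R)=o(N).
$$
Each prime factor of $n$ is weak or lies in $\cP_d$. So there are at most $x^{c+o(1)}$ choices for $n$, as required.
\end{proof}

\section{Testing algorithm}\label{sec:algorithm}

Multiplication, division, and gcd of $k$-bit integers, as well as the extraction of an integer root, take $k^{1+o(1)}$ bit
operations. A remainder tree reduces a $k$-bit integer modulo all primes up to $t$ in $(k+t)^{1+o(1)}$ bit
operations. See \cite{GG} for fast arithmetic. Inputs of bounded size are settled by trial division,
so we continue to assume that $N$ is large.

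Algorithm \ref{alg:period} checks Definition \ref{def:ppp} for a depth $Y\le N^w$. We leave line 3 unspecified for the
moment. Note that the number $M$ on that line has at most $Z^2N$ bits.

\begin{algorithm}[ht]
\caption{Period test}\label{alg:period}
reject if $n$ is a perfect power\;
find $\cQ(n)$ and the multiplication table of each $\cO_q$\;
find a set $\mathcal F$ of primes $\ell\le Y$ that divide $M=n\prod_{q\in\cQ(n)}\Phi_q(n)$\;
reject if a member of $\mathcal F$ divides $n$\;
\For{$q\in\cQ(n)$}{
  reject unless the norm of $\theta_q$ is coprime to $n$ and $\theta_q^{\,n}\equiv\sigma_q\theta_q\bmod n$\;
  \For{$\ell\in\mathcal F$ and $i\ge1$ with $\ell^i\mid\Phi_q(n)$}{
    reject unless the gcd of $n$ and all coordinates of $\theta_q^{(n^q-1)/\ell^i}-1$ is $1$ or $n$\;
  }
}
accept\;
\end{algorithm}

\begin{proposition}\label{prop:cost}
Algorithm \ref{alg:period} accepts every prime. If $\mathcal F$ contains all primes up to $Y$ that divide $M$, then
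any composite it accepts is a period pseudoprime of depth $Y$. Apart from line 3, it takes $N^{2+o(1)}$ bit
operations.
\end{proposition}

\begin{proof}
The first two claims follow from Definition \ref{def:ppp} and Section \ref{sec:facts}, since
$n>\max(Y,R^Z)$. Line 1 takes at most $N$ root extractions. For line 2 we reduce $n$ modulo all primes up to $R$
and test each pair $q,r$. We represent $\cO_q$ in the basis of periods, and each entry of its multiplication table comes from one product
of polynomials modulo $X^r-1$. All of this takes $Z^{O(1)}R^{1+o(1)}=N^{2+o(1)}$ bit operations. A multiplication
in $\cO_q/n\cO_q$ then costs $N^{1+o(1)}$, so line 6 is within the bound.

The powers on line 8 must be computed together. Write $\Phi=\Phi_q(n)$ and $\gamma=\theta_q^{n-1}$, and let
$m_1,\dots,m_k$ be the exact powers of the members of $\mathcal F$ that divide $\Phi$. Start from $\gamma^{\Phi/(m_1\cdots m_k)}$.
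Split the list of the $m_i$ into two halves, pass to each half the current element raised to the product of the other half,
and recurse. This yields all the $\gamma^{\Phi/m_i}$ after $O(\log N)$ levels, each using $O(\log\Phi)$
multiplications. Taking successive $\ell$th powers gives the remaining elements with $O(\log\Phi)$ more.
There are at most $\log_2\Phi\le ZN$ elements, and each requires $q$ gcds. The total over all $q$ is $N^{2+o(1)}$.
\end{proof}

For $Y=N^2$, line 3 can be done completely with a remainder tree. Theorem \ref{thm:count} then gives a first power saving.

\begin{corollary}
With $Y=N^2$ and trial division on line 3, Algorithm \ref{alg:period} takes $(\log n)^{2+o(1)}$ bit operations and accepts at
most $x^{1/2+o(1)}$ composites up to $x$.
\end{corollary}

From now on $Y=N^w$. To carry out line 3 we adapt the hyperelliptic method of \cite{LPP1,LPP2}, taking the curves
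from the digits of $n$.

Let $b=\lceil15\log_2Y\rceil$. A \emph{seed} is a vector $a=(f_0,\dots,f_6,t)$ of integers in $[0,2^b)$. Put
$f=\sum f_iX^i$ and $\Delta=2f_6\operatorname{disc}(f)f(t)$. Over a field $k$ in which $\Delta\ne0$, the curve
$y^2=f(X)/f(t)$ has genus $2$. Let $D_a$ be the class of the divisor $(t,1)-(t,-1)$ on its Jacobian. Define
$m_k(a)$ to be the order of $D_a$ if $\Delta\ne0$ in $k$ and this order is a $Z$-smooth integer up to $Y^3$. In all
other cases put $m_k(a)=0$. When $k=\FF_\ell$ we write $m_\ell(a)$; this depends only on $a$ modulo $\ell$.

These Jacobians form an abelian scheme over $\ZZ[f_0,\dots,f_6,t,\Delta^{-1}]$, with $D_a$ as a section. After fixing
finitely many affine charts, addition and comparison of points are performed by one program, valid over every field in which $\Delta\neq0$,
that uses $O(1)$ field operations and zero tests. Explicit algorithms are given in \cite{GHM}. To find $m_k(a)$, we test
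whether $D_a$ is killed by $\prod_{r\le Z}r^{\lceil3\log_2Y\rceil}$, and if it is we remove primes from this
exponent one at a time. This takes $(Z\log Y)^{O(1)}=N^{o(1)}$ field operations and zero tests.

\begin{lemma}\label{lem:torsion}
For fixed $f$, a prime $\ell$, and $m\ge1$, at most $m^4$ residues $t$ modulo $\ell$ give $m_\ell(a)=m$.
\end{lemma}

\begin{proof}
We may assume that $\ell$ is odd and $f$ is a separable sextic modulo $\ell$. Over $\overline{\FF}_\ell$, identify the curve
with $y^2=f(X)$. Then $D_a$ becomes the class of $P-\iota P$, where $\iota$ is the hyperelliptic involution and $P\ne\iota P$ is a
point above $t$. If two such points $P,P'$ give the same class, then $P+\iota P'$ is linearly equivalent to $P'+\iota P$. In
genus $2$ these divisors must be equal or canonical, and in either case $P=P'$. Finally, $J_f$ has at most $m^4$ points
killed by $m$.
\end{proof}

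\begin{lemma}\label{lem:separate}
Let $N<\ell\le Y$, and let $\ell'$ be any other prime. The proportion of seeds $a$ with
$m_\ell(a)\ne m_{\ell'}(a)$ is greater than $(\log N)^{-4}$.
\end{lemma}

\begin{proof}
We first show that for each integer $m\ge0$,
\begin{equation}\label{eq:avoid}
|\{a\in\FF_\ell^8: m_\ell(a)\notin\{0,m\}\}|\ge\ell^8(\log N)^{-3}.
\end{equation}
Apply Lemma \ref{lem:smooth} with $y=Z$ to the interval $I=(\ell^2,\ell^2+\frac12\ell^{3/2}]$ and to $\frac12I$, and
subtract. We find that $I$ contains $(\frac14+o(1))\rho(u)\ell^{3/2}$ odd $Z$-smooth integers $z$, where
$u=2\log\ell/\log Z=O(w^2)$. Here $\rho(u)=(\log N)^{-o(1)}$. Discard the exceptions in Lemma \ref{lem:lpp}. If
$m>\ell^{1/5}$, discard also the $O(\ell^{13/10})$ multiples of $m$. Almost all of the $z$ remain, and since
$\log\ell\le w\log N$ they are the orders of $J_f(\FF_\ell)$ for at least $\ell^7(\log N)^{-2-o(1)}$ sextics $f$.

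For each such $f$, Weil's bound gives $\ell/2+O(\sqrt\ell)$ values of $t$ with $f(t)$ a nonzero square. For these $t$
the order of $D_a$ divides $z$, so $m_\ell(a)\ne0$. If $m>\ell^{1/5}$, this order is not $m$. If $1\le m\le\ell^{1/5}$, it is
$m$ for at most $\ell^{4/5}$ values of $t$, by Lemma \ref{lem:torsion}. This proves \eqref{eq:avoid}.

Suppose $\ell'\le Y^{13}$. Then $\ell\ell'\le2^b/Y$, so each residue vector modulo $\ell\ell'$ accounts for a proportion
$(1+o(1))(\ell\ell')^{-8}$ of the seeds. The lemma follows on fixing $a$ modulo $\ell'$ and using \eqref{eq:avoid} with
$m=m_{\ell'}(a)$.

Suppose instead that $\ell'>Y^{13}$. By \eqref{eq:avoid}, a proportion at least $\frac12(\log N)^{-3}$ of the seeds have
$m_\ell(a)\ne0$. Fix the integers $f_i$ and the class of $t$ modulo $\ell$ so that $m=m_\ell(a)\ne0$. The values of $t$
in this class form a progression with difference $\ell$ and at least $Y^{14}$ terms. By Lemma \ref{lem:torsion},
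those with $m_{\ell'}(a)=m$ lie in at most $Y^{12}$ classes modulo $\ell'$. They make up a proportion at most
$Y^{12}(1/\ell'+Y^{-14})=o(1)$ of the progression, and the lemma follows again.
\end{proof}

Although $\ell'$ ranges over infinitely many primes, there are few cases to distinguish.

\begin{lemma}\label{lem:functions}
As $\ell$ runs over all primes, only $Y^{O(1)}$ distinct functions $m_\ell$ on the set of seeds occur.
\end{lemma}

\begin{proof}
For each of the $Y^{O(1)}$ pairs consisting of a seed $a$ and an integer $1\le m\le Y^3$, run over $\QQ$ the program that tests
whether $\Delta=0$ and, if not, tests whether $mD_a=0$ by doubling and adding. It makes $O(\log Y)$ field operations. Each
operation increases the largest bit length by at most a constant factor, so every rational number that appears has
$Y^{O(1)}$ bits. Hence only $Y^{O(1)}$ primes divide the numerator or denominator of a nonzero number appearing in any of these runs.
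Modulo every other prime $\ell$, all the runs take the same branches as over $\QQ$, and so $m_\ell=m_\QQ$.
\end{proof}

\begin{proposition}\label{prop:factor}
There is a deterministic algorithm that, given an $N$-bit integer $n$ and a positive integer $M$ of at most $Z^2N$ bits,
uses $N^{2+o(1)}$ bit operations to output a set of primes up to $Y$ dividing $M$. Unless $n$ lies in an exceptional set of
size at most $2^{o(N)}$, which does not depend on $M$, the output contains all such primes.
\end{proposition}

\begin{proof}
Put $\lambda=16bw=O(w^2\log N)$. Cut the digits of $n$ into $\lfloor N/\lambda\rfloor$ blocks of length $\lambda$, ignoring any that are
left over. Apply Lemma \ref{lem:guv} to each block, with $m=8b$ and $\eta=(\log N)^{-4}$. This produces a list of
$N^{1+o(1)}$ seeds. Call $n$ exceptional if there are primes $N<\ell\le Y$ and $\ell'\ne\ell$ for which the list misses the set
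$\{a:m_\ell(a)\ne m_{\ell'}(a)\}$. By Lemmas \ref{lem:guv} and \ref{lem:separate}, any one of these sets is missed by at most
$$
(2^{16b})^{N/\lambda}\,2^\lambda=2^{N/w+\lambda}
$$
values of $n$. By Lemma \ref{lem:functions} there are only $Y^{O(1)}$ such sets. So at most $2^{o(N)}$ values of $n$ are exceptional.

The algorithm maintains a factorization of $M$ into pairwise coprime pieces, starting with $M$ itself. For each listed seed $a$
and each piece $M'$, run the program for $m_k(a)$ with arithmetic modulo $M'$. When it tests whether an element $c$ is
zero, compute $M_0=\gcd(M',c^h)$ with $h=\lceil\log_2M'\rceil$. Replace $M'$ by the coprime pieces $M_0$ and $M'/M_0$,
dropping a piece equal to $1$. Follow the zero branch modulo $M_0$ and the other branch modulo $M'/M_0$.

Modulo each prime $\ell\mid M$, this computation agrees with the true computation over $\FF_\ell$. So every element to be
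inverted is a unit, and two primes that remain in the same piece have the same value of $m_\ell(a)$. The pieces have
$N^{1+o(1)}$ bits in total and the program has $N^{o(1)}$ steps. Thus each seed costs $N^{1+o(1)}$, and all of them together cost
$N^{2+o(1)}$.

If $n$ is not exceptional, each prime factor of $M$ in $(N,Y]$ ends in a piece that is a power of that prime. For each piece $M'$
and each $1\le v\le\log_2M'$, test whether $M'$ is the $v$th power of an integer up to $Y$, and output that integer if it is
prime \cite{AKS}. Find the prime factors up to $N$ by trial division. These steps also take $N^{2+o(1)}$ bit operations.
\end{proof}

\begin{theorem}\label{thm:main}
With $Y=N^w$, and with line 3 performed as in Proposition \ref{prop:factor}, Algorithm \ref{alg:period} is deterministic,
takes $(\log n)^{2+o(1)}$ bit operations, accepts every prime, and accepts at most $x^{o(1)}$ composites up to $x$.
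\end{theorem}

\begin{proof}
Only the last claim is not contained in Propositions \ref{prop:cost} and \ref{prop:factor}. An $N$-bit composite that is accepted is
either exceptional in the sense of Proposition \ref{prop:factor} or a period pseudoprime of depth $N^w$. By Theorem
\ref{thm:count} with $\beta=1/w$, there are at most $2^{o(N)}$ of these in all. Now sum over $N\le\log_2x+1$.
\end{proof}

There are $\gg2^N/N$ primes with $N$ bits, so we also obtain the following.

\begin{corollary}
Draw $N$-bit integers uniformly at random until the algorithm of Theorem \ref{thm:main} accepts one. The result is composite
with probability at most $2^{-N+o(N)}$.
\end{corollary}

\section{Conclusions and future work}

At essentially the cost of one strong test, the exponent in the count of pseudoprimes can be brought from $1$ down to $0$.
Because the exceptional set is so small, the inputs need not be uniformly distributed. For any fixed $\epsilon>0$ and any
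distribution on $N$-bit integers that gives no integer more mass than $2^{-\epsilon N}$, the test errs with probability at most
$2^{-\epsilon N+o(N)}$.

We have not shown that primality can be decided in nearly quadratic time on every input, and we do not know whether
infinitely many composites pass Algorithm \ref{alg:period}. One obstacle is the weak primes. We can count them, but
we cannot show that a particular $n$ has none as a factor. A table of $x^{o(1)}$ exceptions would make the test exact up to $x$, and
it would be interesting to build that table in deterministic time $x^{o(1)}$.

Our terms $o(1)$ decay very slowly, and we make no claim that the algorithm is practical. The version of depth $N^2$ needs only
trial division and arithmetic with periods, and an explicit bound for a variant with a few small degrees $q$ would be useful.

\end{document}
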